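# Abelian subgroups of bounded index under non-negative Ricci curvature: the sharp dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of a closed 4-manifold with non-negative Ricci curvature has an abelian subgroup of universally bounded index. We also construct closed 5-manifolds with positive Ricci curvature for which no such bound exists. This answers a question of Kapovitch–Wilking in the dimensions $4\le n\le 8$ left open by the examples of Bruè–Naber–Semola.

## Introduction

Fukaya and Yamaguchi [FY] conjectured that the fundamental group of an $n$-manifold with non-negative sectional curvature has an abelian subgroup of index at most $C(n)$. This holds for $n\le4$ by [BNS2], whose proof relies on Gromov's Betti number estimate; see [Wi] for results in the presence of torus actions. Under a Ricci bound there is no such estimate. Nevertheless, Kapovitch and Wilking [KW] proved that the fundamental group of a closed $n$-manifold with $\mathrm{Ric}\ge0$ has a *nilpotent* subgroup of index at most $C(n)$. They asked the following, which also appears as [PR, Conjecture 2.22].

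**Question.** *Is there a constant $C(n)$ such that the fundamental group of every closed $n$-manifold with $\mathrm{Ric}\ge0$ has an abelian subgroup of index at most $C(n)$?*

The answer is positive for $n\le3$, by Hamilton's classification [Ha]. It is negative for $n\ge9$, by Bruè, Naber and Semola [BNS1]. They build non-free actions of finite Heisenberg groups on 4-manifolds with $\mathrm{Ric}>0$, and make them free on a bundle with five-dimensional fibres. We settle the remaining dimensions.

**Theorem.** *The answer to the Question is positive if and only if $n\le4$. More precisely, the following hold.*

- *There is a constant $C$ such that the fundamental group of every closed manifold with $\mathrm{Ric}\ge0$ and dimension at most $4$ has an abelian subgroup of index at most $C$.*
- *For all $n\ge5$ and $k\ge2$, there is a closed $n$-manifold $M$ with $\mathrm{Ric}>0$ such that every abelian subgroup of $\pi_1(M)$ has index at least $k$.*

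### Overview of the proof

One motivation for studying the Question is Brena's example [Br]. It exploits an involution which is free on the Eguchi–Hanson space, although its limit fixes the vertex of the asymptotic cone. In Gibbons–Hawking coordinates, this involution rotates the base about an axis, and it is free because it shifts the fibres over that axis.

(a) In dimension five, similar shifts occur for two rotations of $S^3$ at once, with torus fibres. The shift over each axis jumps at the poles of the potential, so the lifted rotations do not commute. The size of the shifts can still be chosen to make the action free. The underlying four-dimensional metric is that of [BNS1], with different poles.

(b) In dimension four, there is an obstruction. If $M$ is oriented and $\pi_1(M)$ is finite, then $H_3(M;\mathbb Z)=0$. On the other hand, a nilmanifold carrying a non-abelian finite group is detected by a linking form. We show that large commutators force $M$ to contain a neck with the homological features of a nilmanifold. The neck may contain arbitrarily many bubbles like Brena's, so we never claim that it is a fibre bundle. We only use its local topology at one point.

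The passage from one scale to the next in (b) is modelled on [FY, KW]. Our choice of a good level set is in the spirit of [ChN], and estimating distortion along a flow is an idea from [CoN, KW].

## The five-dimensional example

**Theorem 1.** *For every $k\ge2$, there is a closed simply connected 5-manifold $P$ with $\mathrm{Ric}>0$ and a free isometric action of a group $G=\langle a,b\rangle$ of order $k^3$, in which $a^k=b^k=[a,b]$ is central of order $k$.*

### The torus bundle

Let $\gamma$ be the round metric on $S^3\subset\mathbb C^2$, and let $\omega=e^{\pi i/k}$. The rotations
$$\bar a(z_1,z_2)=(z_1,\omega^2z_2),\qquad \bar b(z_1,z_2)=(\omega^2z_1,z_2)$$
generate $\Gamma\cong(\mathbb Z/k)^2$. Call the $4k$ points $(\omega^j,0)$ and $(0,\omega^j)$ *poles*, and let $B$ be their complement. We assign to them the charges
$$q(\omega^j,0)=-q(0,\omega^j)=\begin{cases}(1,0)&j\text{ even},\\(1,1)&j\text{ odd}.\end{cases}$$
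The charges are $\Gamma$-invariant and sum to zero. Hence $-\Delta(u,u')=2\pi\sum_p q(p)\delta_p$ has a $\Gamma$-invariant solution. At distance $r$ from a pole $p$, it equals $\frac12q(p)\cot r$ plus a smooth function.

The closed form $-*d(u,u')$ has flux $2\pi q(p)$ around $p$. It is therefore the curvature of a connection $(\eta,\eta')$ on a principal bundle $P^\circ\to B$ with group $T^2=(\mathbb R/2\pi\mathbb Z)^2$. Since $B$ is simply connected and the charges span $\mathbb Z^2$, the space $P^\circ$ is simply connected.

Near $p$, use the basis $q(p),(0,1)$ of $\mathbb Z^2$. Then $P^\circ$ is the product of a punctured ball in $\mathbb C^2\ni w$ with $S^1$. Here $r=|w|^2/2$, and the circle generated by $q(p)$ acts by the Hopf action. In a suitable gauge, the connection is the standard one plus the radial primitive of a smooth 2-form on the base.

Adding the circles $\{0\}\times S^1$, we obtain a closed simply connected 5-manifold $P$. The circle $\{0\}\times S^1\subset T^2$ acts freely on $P$, with quotient a closed 4-manifold $X$. The real Euler class of $P\to X$ is non-zero by the Gysin sequence, because the two components of $q$ are not proportional.

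### The group

Every element of $\Gamma$ has a connection-preserving lift to $P^\circ$, unique up to $T^2$. The lifts form a compact group $\mathcal G$, which is a central extension of $\Gamma$ by $T^2$. They respect the radial primitives, so they act by elements of $U(2)\times S^1$ in the charts above. Hence $\mathcal G$ acts smoothly on $P$.

Let $a,b$ be lifts of $\bar a,\bar b$. Over a point $x\in B$ of the axis $\{z_2=0\}$, the map $a$ acts as an element $\tau(x)\in T^2$, and $\tau$ is locally constant. A small semicircle avoiding a pole $p$ and its image under $\bar a$ bound a lune of flux $2\pi q(p)/k$. So $\tau$ jumps by $\pm2\pi q(p)/k$ at $p$, with a sign independent of $p$. As $\bar b$ moves $x$ past two consecutive poles,
$$c:=[a,b]=\pm\big(\tau(\bar bx)-\tau(x)\big)=\pm\tfrac{2\pi}{k}(2,1).$$

The group $\langle c\rangle$ has order $k$ and meets trivially the circles generated by $(1,0)$ and $(1,1)$. These circles are the only non-trivial isotropy groups of $T^2$, so $\langle c\rangle$ acts freely.

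We now adjust the shifts. Multiplying $a$ and $b$ by elements of $T^2$, we arrange that $a^k=b^k=c$. Then $G=\langle a,b\rangle$ has order $k^3$. The stabilizer in $G$ of any point projects into $\langle\bar a\rangle$ or $\langle\bar b\rangle$, so it lies in $\langle a\rangle$ or $\langle b\rangle$. These groups are cyclic of order $k^2$, and each of their non-trivial subgroups meets $\langle c\rangle$ non-trivially. Hence $G$ acts freely on $P$.

### The metric

Let $\beta$ be a smooth convex function with $\beta(s)=|s|$ for $|s|\ge1$. Following [BNS1], we consider on $X$ the $\mathcal G$-invariant metric
$$g=V\gamma+\varepsilon^2V^{-1}\eta^2,\qquad V=1+\varepsilon\beta(u).$$

We check that $g$ is smooth at a pole. There $V=\varepsilon A|w|^{-2}$, where $A$ and $(A-1)|w|^{-2}$ are smooth in $w$. Let $\gamma_0$ be the flat metric in normal coordinates and $\eta_0$ the Hopf connection. Then $|w|^{-2}\gamma_0+|w|^2\eta_0^2$ is the Euclidean metric of $\mathbb C^2$. The tensors $|w|^{-2}(\gamma-\gamma_0)$ and $|w|^2\eta_0$ are smooth and vanish at $0$, and $\pm\eta-\eta_0$ is smooth. Thus $g/\varepsilon$ is $A$ times the Euclidean metric, plus a smooth tensor vanishing at $0$.

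Let $e$ be the unit vertical vector and let $Y$ be horizontal. The formulas for circle-invariant metrics, together with $\Delta u=0$, give $\mathrm{Ric}(e,Y)=0$ and
$$\mathrm{Ric}(e,e)=\frac\lambda V,\qquad \mathrm{Ric}(Y,Y)=(2-\lambda)\gamma(Y,Y)+\frac{\varepsilon^2(1-\beta'^2)}{2V^2}du(Y)^2,$$
where
$$\lambda=\frac{\varepsilon V\beta''+\varepsilon^2(1-\beta'^2)}{2V^2}|du|_\gamma^2\ge0.$$
The function $\lambda$ is supported in the compact set $\{|u|\le1\}\subset B$. It is $O(\varepsilon)$ and does not vanish identically. So for small $\varepsilon$ we have $\mathrm{Ric}\ge0$, and $\mathrm{Ric}>0$ at some point.

The next two lemmas are equivariant forms of results of [Au, Eh] and [BB], respectively.

**Lemma 2.** *Let $g$ be a metric on a closed connected manifold of dimension $n\ge3$, with $\mathrm{Ric}\ge0$ everywhere and $\mathrm{Ric}>0$ at some point. Then there is an $\mathrm{Isom}(g)$-invariant metric with $\mathrm{Ric}>0$.*

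*Proof.* Let $Z$ be the compact set where $\mathrm{Ric}$ is degenerate, and choose a function $h$ without critical points on $Z$. For large $A$, the function $f=-e^{Ah}$ satisfies $(n-2)\nabla^2f+(\Delta f)g<0$ on $Z$. This inequality survives averaging over $\mathrm{Isom}(g)$. For small $s>0$, the Ricci tensor of $e^{2sf}g$ is then
$$\mathrm{Ric}-s\big((n-2)\nabla^2f+(\Delta f)g\big)+O(s^2)>0.\qquad\square$$

**Lemma 3.** *Let $P\to X$ be a principal circle bundle with non-zero real Euler class over a closed connected manifold with $\mathrm{Ric}>0$. Let a compact group act on $P$ by bundle automorphisms covering isometries. Then $P$ has an invariant metric with $\mathrm{Ric}>0$.*

*Proof.* By averaging, choose an invariant connection with harmonic curvature $F$. Give the fibres a small constant length. The horizontal Ricci curvature is positive, the mixed terms vanish, and the vertical term is a positive multiple of $|F|^2\not\equiv0$. Apply Lemma 2. $\square$

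### Proof of Theorem 1

Apply Lemma 2 to $(X,g)$, and then Lemma 3 to $P\to X$ with the group $\mathcal G$. $\square$

## A homological obstruction

Let $\hat G$ be a central extension of $\mathbb Z^2$ by a finite cyclic group $\langle z\rangle$. Then $B\hat G$ fibres over $T^2$ with fibre $B\langle z\rangle$. Intersection with a fibre defines a homomorphism $H_3(\hat G;\mathbb Z)\to H_1(\langle z\rangle;\mathbb Z)=\langle z\rangle$, which we call the *fibre class*.

**Proposition 4.** *Let $\pi:\hat G\to G$ be a surjection onto a finite group, injective on $\langle z\rangle$. If some $w\in H_3(\hat G;\mathbb Z)$ has fibre class $z$ and $\pi_*w=0$, then $G$ is abelian.*

*Proof.* Let $s$ be the order of $z$. Let $a,b$ lift a basis of $\mathbb Z^2$, and write $[a,b]=z^r$ with $1\le r\le s$. Write $r/s=r_0/m$ in lowest terms. Then $m$ divides $s$ and is the order of $[a,b]$.

Let $\mathrm{Nil}_r$ be the circle bundle over $T^2$ with Euler number $r$. Its fundamental group maps naturally onto $\hat G$, and the resulting class has fibre class $z$ for one of the two orientations. Since $H_2(\langle z\rangle;\mathbb Z)=0$, the Serre spectral sequence shows that
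$$w=[\mathrm{Nil}_r]+w_0,$$
where $w_0$ comes from $H_3(\langle z\rangle;\mathbb Z)\cong\mathbb Z/s$.

The subgroup $\hat A=\langle a^m,b,z\rangle$ is abelian of index $m$. Its image $A$ has index $m$ in $G$, since $\pi(a)^j$ commutes with $\pi(b)$ only if $m\mid j$. By naturality, the transfer of $w$ to $\hat A$ vanishes in $H_3(A;\mathbb Z)$. This transfer is $[\mathrm{Nil}_{rm}]+mw_0$, because $z$ is central.

Choose a character $\chi:A\to\mathbb Q/\mathbb Z$ with $\chi(\pi z)=1/s$, and let $\delta\chi\in H^2(A;\mathbb Z)$ be its Bockstein. We evaluate $\chi\cup\delta\chi$ on the transfer.

The torsion of $H_1(\mathrm{Nil}_{rm})$ is generated by the fibre, which has order $rm$ and self-linking number $\pm1/(rm)$. Hence the value on $[\mathrm{Nil}_{rm}]$ is $\pm rm/s^2=\pm r_0/s$. The value on $mw_0$ is a multiple of $m/s$. The sum vanishes in $\mathbb Q/\mathbb Z$, so $m$ divides $r_0$. Thus $m=1$. $\square$

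## Collapsing four-manifolds

Call a closed oriented 4-manifold *admissible* if it has $\mathrm{Ric}\ge0$ and its fundamental group is finite and nilpotent of class at most $2$.

**Theorem 5.** *There is an integer $e$ such that, for every admissible $M$, the commutator subgroup of $\pi_1(M)$ has exponent dividing $e$.*

This section contains the proof.

### Conventions and standard facts

Throughout, $M_i$ is a sequence of admissible manifolds and $G_i=\pi_1(M_i)$. We pass to subsequences freely. We say that $(G_i)$ is *tame* if the exponents of $[G_i,G_i]$ are bounded along a subsequence. Our goal is to show that every sequence is tame. Commutators in $G_i$ are bilinear, so it suffices to find tame subgroups of bounded index.

Convergence is in the pointed measured Gromov–Hausdorff sense, with renormalized measures. Besides the Bishop–Gromov, segment and Poincaré inequalities, we use the following results from [CC1, CC2, CoN, FY, Gi, KL, MN].

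**(F1)** A limit space containing a line splits it off as a metric measure product. The isometry group of a limit space is a Lie group. The space has a dimension $k\le4$, meaning that almost every point has the unique measured tangent $\mathbb R^k$; such points are called regular. A compact factor of dimension $0$ is a point. One of dimension $1$ is a circle with uniform measure, or an interval with continuous density.

**(F2)** The dimension is $4$ exactly in the non-collapsed case. Then volumes converge, and the singular set has codimension at least $2$. If such a limit is smooth, the approximations can be realized on bounded sets by topological embeddings (Reifenberg theorem).

**(F3)** For $u=(u_1,\dots,u_k)$, set
$$E(u)=|\nabla^2u|+|\nabla^2u|^2+\sum_{\alpha,\beta}|\langle\nabla u_\alpha,\nabla u_\beta\rangle-\delta_{\alpha\beta}|.$$
A sequence of harmonic maps is *splitting* if, on balls of each fixed radius, the maps are uniformly Lipschitz and the average of $E$ tends to $0$. The limit space is then $\mathbb R^k\times Y$, and the maps converge to the projection. Conversely, if the limit is $\mathbb R^k\times Y$, such maps exist.

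**(F4)** If $M_i\to\mathbb R^k\times Y$, then $(\tilde M_i,G_i)$ converges equivariantly to $(\mathbb R^k\times Z,H)$. The group $H$ acts trivially on $\mathbb R^k$, and $Z/H=Y$.

### The first collapsing scale

**Lemma 6.** *Let $(M_i,q_i)\to\mathbb R^k$, let $u_i:B_1(q_i)\to\mathbb R^k$ be harmonic, and let $0<\rho_i\to0$. Assume the following.*

*(a) Whenever $\rho_i\le r_i\to0$, the maps $r_i^{-1}(u_i-u_i(q_i))$ are splitting on $(r_i^{-1}M_i,q_i)$.*

*(b) $|u_i(y)-u_i(q_i)|>\frac12d(y,q_i)$ whenever $\rho_i<d(y,q_i)\le\frac1{10}$.*

*Then $(\rho_i^{-1}M_i,q_i)\to\mathbb R^k\times Y$ with $Y$ compact. If the inequality in (b) fails for some $y$ at distance $\rho_i$, then $Y$ is not a point. Moreover, loops at $q_i$ of bounded length are, in $G_i$, products of loops of length $O(\rho_i)$.*

*If $(M_i,p_i)\to\mathbb R^k$ with $1\le k\le3$, such data exist with $d(p_i,q_i)\to0$, with $u_i$ converging to the identity, and with $Y$ not a point.*

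*Proof.* The assertions on $Y$ follow from (F3) and (b). For the same reason, $(r_i^{-1}M_i,q_i)\to\mathbb R^k$ whenever $r_i$ is bounded and $r_i/\rho_i\to\infty$.

Suppose that $g_i$ displaces a lift $\tilde q_i$ by such an $r_i$. By (F4), a midpoint of $\tilde q_i$ and $g_i\tilde q_i$ is $o(r_i)$-close to the orbit of $\tilde q_i$. So $g_i$ is a product of two elements of displacement at most $2r_i/3$. Iterating proves the assertion on loops.

For existence, take splitting maps $u_i$. The weak $L^1$ maximal inequality gives points $q_i$ such that $d(p_i,q_i)\to0$ and the averages of $E(u_i)$ over $B_r(q_i)$ tend to $0$ uniformly for $r\le1$. This gives (a). Let $\rho_i$ be the largest distance $d(y,q_i)\le\frac1{10}$ at which the inequality in (b) fails. It is positive because $du_i$ has a kernel, and it tends to $0$. $\square$

### Fibre classes and necks

Fix a small $\delta>0$. A point $x$ is *$r$-regular* if there is a continuous $\delta r$-approximation $F$ from $B_{r/\delta}(x)$ to a ball in $\mathbb R^3$. After smoothing $F$, the preimage of a regular value close to $F(x)$ is an oriented 1-cycle in $B_r(x)$. Loops in $B_r(x)$ are products of loops at $x$ of length at most $3r$.

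**Lemma 7.** *If $\delta$ is small enough and $x$ is an $r$-regular point of an admissible manifold, then the loops at $x$ of length at most $10r$ generate a cyclic subgroup of the fundamental group. The class $z(x)$ of the cycle above is a generator.*

*Proof.* Otherwise, take counterexamples with $r=1$ and $\delta_i\to0$, and apply Lemma 6 with $k=3$. The limit $\mathbb R^3\times Y$ has dimension $4$, so $Y$ is a circle by (F1) and (F2).

By the Reifenberg theorem, a ball about $q_i$ of radius any fixed multiple of $\rho_i$ lies in a chart $B^3\times S^1$. In this chart, $\rho_i^{-1}(u_i-u_i(q_i))$ is uniformly close to the projection. By Lemma 6, the group in question is generated by the class of $S^1$.

By (b), the fibres of $u_i$ over values very close to $u_i(q_i)$ lie in the chart. So they are homologous to $\pm S^1$. Finally, $F_i$ is uniformly close to $u_i$ up to an isometry, and the linear homotopy between them keeps the fibres in $B_1(x_i)$. This is a contradiction. $\square$

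The same linear homotopy shows that changing $F$ replaces $z(x)$ by $z(x)^{\pm1}$, according to orientation. Viewed as a deck transformation, $z^{\pm1}$ is thus locally constant on the lifts of $r$-regular points. We obtain the following rule.

**(T)** *Let $b$ be an isometry of the universal cover which normalizes the deck group. If $\tilde x$ and $b\tilde x$ are joined by a path lying over $r$-regular points, then $bzb^{-1}=z^{\pm1}$. If $b$ is a deck transformation and the maps $F$ along the projected loop are consistently oriented, then $bzb^{-1}=z$.*

**Lemma 8.** *Let $S_i$ be closed flat surfaces with injectivity radii bounded below, let $w>3$, and let $U_i\subset M_i$ be open. Let $F_i:U_i\to S_i\times(-w,w)$ be proper continuous maps with $o(1)$-dense image. Assume that*
$$|d(F_ix,F_iy)-d(x,y)|=o(1)$$
*uniformly over the pairs for which one of the two distances is at most $1$. Then, for large $i$, the based loops in $F_i^{-1}(S_i\times[-w+3,w-3])$ generate a subgroup of $G_i$ which has an abelian subgroup of index at most $2$.*

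*Proof.* We omit $i$. Replacing $U$ by a double cover, we may assume that $S$ is a torus; below we only need $U\to M$ to be a local isometry. For a fixed small $r$, all points over $S\times[-w+1,w-1]$ are $r$-regular, with charts consistently oriented by $F$. By (T), the element $z$ commutes with the loops in this region.

Paths in the target can be lifted with error $o(1)$. Hence one component $W$ of $F^{-1}(S\times(-w+2,w-2))$ contains $F^{-1}(S\times[-w+3,w-3])$, and $\pi_1(W)\to\pi_1(S)=\mathbb Z^2$ is onto.

If a loop in $W$ has contractible image, we lift the edges of a fine triangulation of a null-homotopy. This writes the loop as a product of conjugates of short loops, so it represents a power of $z$ in $G$. Therefore the image $\hat G$ of $\pi_1(W)$ in $G\times\mathbb Z^2$ is a central extension of $\mathbb Z^2$ by $\langle z\rangle$. Let $G'$ be its image in $G$.

Smooth $F$, and let $\Sigma\subset W$ be the preimage of $S\times\{t\}$ for a generic $t$ close to $0$. By Lemma 7, $[\Sigma]\in H_3(\hat G;\mathbb Z)$ has fibre class $z^{\pm1}$. On the other hand, $W$ lifts to the cover $M'$ of $M$ with group $G'$, and
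$$H_3(M';\mathbb Z)\cong H^1(M';\mathbb Z)=0.$$
So $[\Sigma]$ vanishes in $H_3(G';\mathbb Z)$. By Proposition 4, $G'$ is abelian. $\square$

### The limit group

**Lemma 9.** *Let $(M_i,p_i)\to\mathbb R^k\times Y$, with $k\ge0$ and $Y$ compact. Assume that $G_i$ is generated by loops of bounded length. Then there are normal subgroups $K_i\subset G_i$ and a discrete group $\Lambda$ with the following properties.*

1. *$N_i:=\tilde M_i/K_i$ converges to $\mathbb R^k\times\mathbb R^l\times Y_0$, with $Y_0$ compact. At any points at bounded distance from the base points, $K_i$ is generated by loops of length $o(1)$.*
2. *$\Lambda$ acts effectively and properly on $\mathbb R^l\times Y_0$, with quotient $Y$. It acts on $\mathbb R^l$ through a lattice of translations, with finite kernel.*
3. *There are epimorphisms $\Lambda\to G_i/K_i$ under which the actions on $N_i$ converge to the action of $\Lambda$.*

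*In particular, $Y$ maps to the torus $T^l$, surjectively on fundamental groups. If $l=0$, then $K_i$ has bounded index.*

*Proof.* The group $H$ of (F4) is a nilpotent Lie group. Let $K_i(\varepsilon)$ be generated by the elements moving each point of $B_{1/\varepsilon}(\tilde p_i)$ by less than $\varepsilon$. Fix $\varepsilon_0$ so small that limits of such elements, for $\varepsilon=\varepsilon_0$, lie in the identity component $H^0$.

Every neighbourhood of the identity in $H^0$ generates $H^0$. So if $g_i\to h\in H^0$, then $g_i\in K_i(\varepsilon)$ for each $\varepsilon$ and all large $i$. It follows that
$$K_i':=K_i(\varepsilon_0)=K_i(\varepsilon_i)\qquad\text{for some }\varepsilon_i\to0.$$
Conjugating by generators of bounded length, we also see that $K_i'$ is normal for large $i$. Its limit $H'\supset H^0$ is open and normal in $H$. If $g_i\to h\in H'$, then $g_i\in K_i'$ for large $i$.

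The discrete group $H/H'$ acts properly on $Z/H'$, with a finite kernel $H''/H'$. Let $K_i$ be generated by $K_i'$ and by approximations of representatives of $H''/H'$. Then $K_i$ is normal and converges to $H''$. Again, $g_i\to h\in H''$ implies $g_i\in K_i$ for large $i$. Each coset of $H'$ in $H''$ contains an element fixing any prescribed point. This gives the statement on generators in (1).

The group $\Lambda=H/H''$ acts effectively, properly and cocompactly on $Z/H''$. By the splitting theorem and cocompactness, $Z/H''=\mathbb R^l\times Y_0$ with $Y_0$ compact. The image of $\Lambda$ in $\mathrm{Isom}(\mathbb R^l)$ is a nilpotent crystallographic group. Its linear parts are unipotent and of finite order, hence trivial. This proves (1) and (2).

Finally, $\Lambda$ is finitely presented. Sending its generators to approximating elements defines a homomorphism to $G_i/K_i$ for large $i$. It is onto, because generators of bounded length subconverge. $\square$

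### Collapse to a cylinder

**Proposition 10.** *In Lemma 9, suppose that $k=l=1$, that $Y_0$ is a point, and that $(K_i)$ is tame. Then $(G_i)$ is tame.*

*Proof.* We often omit $i$. After scaling, $M\to\mathbb R\times(\mathbb R/\mathbb Z)$ and $N\to\mathbb R^2$. The group $G/K$ is generated by the class of an element $b$, which converges to the translation by $(0,1)$.

**Step 1: harmonic coordinates.** We need a harmonic map $u=(t,\theta):B_{100}(p)\to\mathbb R\times(\mathbb R/\mathbb Z)$ converging to the identity, with the bounds in (F3).

The function $t$ is given by (F3). For $\theta$, patch local splitting functions together using cut-off functions with bounded gradient and Laplacian [CC1]. On overlaps, the differences of these functions and of their gradients tend to zero uniformly. Hence so does the Laplacian of the patched map. Solving a Dirichlet problem makes it harmonic, and the correction is uniformly small by the maximum principle. The gradient estimate and Bochner's formula then give the required bounds.

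On bounded regions of $N$, the map $\theta$ lifts to a real function with $\theta\circ b=\theta+1$. We work in $N$, in a range $|\theta|\le n+3$, where $n$ is a constant fixed in Step 4.

**Step 2: a good level set.** The flux $v=\int_{\{t=s\}\subset M}|\nabla t|$ does not depend on $s$, and it is comparable to $\mathrm{vol}\,B_1(p)$. Apply the one-dimensional maximal inequality to the push-forward of $E(u)\,d\mathrm{vol}$ by $t$. After adding a constant in $[-1,1]$ to $t$, we get
$$\int_{\{|t|\le r\}}E(u)\le\delta_i\,rv\qquad\text{for all }r\le5,\qquad\text{where }\delta_i\to0.\tag{1}$$
Set $\Sigma=\{t=0\}$ and
$$\xi=|\nabla t|^2\nabla\theta-\langle\nabla t,\nabla\theta\rangle\nabla t,\qquad J=|\nabla t|^2|\nabla\theta|^2-\langle\nabla t,\nabla\theta\rangle^2.$$
Then $\xi t=0$, $\xi\theta=J$ and $|\nabla\xi|\le C|\nabla^2u|$.

Fix a smooth $\psi\ge0$, supported in $[-\frac12,\frac12]$, with integral $1$. For $r\le1$, define
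$$\psi_{r,s}=\psi(t/r)\,\psi((\theta-s)/r),\qquad I_f(r,s)=\int_NfJ\psi_{r,s}.$$
Since $J\partial_s\psi_{r,s}=-\xi\psi_{r,s}$, we have $\partial_sI_f=\int\psi_{r,s}\,\mathrm{div}(f\xi)$. Therefore
$$\operatorname*{osc}_{|s|\le n+1}I_f(r,s)\le Cr\int_{\{|t|\le r,\ |\theta|\le n+2\}}\big(|\xi f|+|f||\nabla^2u|\big).\tag{2}$$
The mean of $I_1(r,\cdot)$ over a period is $r\int_MJ\psi(t/r)$. Also $|J-|\nabla t|^2|\le CE(u)$. So the coarea formula, (1) and (2) give
$$I_1(r,s)=(1+o(1))\,r^2v,\qquad\text{uniformly in }r\le1\text{ and }s.\tag{3}$$
Letting $r\to0$, we see that $\theta$ takes every value on $\Sigma$.

Let $\rho$ be the maximum of $d(x,y)$ over all pairs with $x\in\Sigma$, $d(x,y)\le\frac1{10}$ and $|u(x)-u(y)|\le\frac12d(x,y)$. Then $0<\rho\to0$. For $x\in\Sigma$ and $\rho\le r\le\frac1{100}$, the definition gives
$$\{|u-u(x)|\le r\}\subset\bar B_{2r}(x).\tag{4}$$
By (3), (4) and volume doubling, $\mathrm{vol}\,B_r(x)\ge cr^2v$. Hence (1) yields
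$$\frac{r^2}{\mathrm{vol}\,B_r(x)}\int_{B_r(x)}|\nabla^2u|^2\le C\delta_ir.$$
The square roots of these bounds are summable over dyadic $r$. By the Poincaré inequality, the averages of $|\langle\nabla u_\alpha,\nabla u_\beta\rangle-\delta_{\alpha\beta}|$ on all these balls tend to zero uniformly.

Thus Lemma 6 applies to $N$ at *every* sequence of points of $\Sigma$, with the same $\rho$. We denote the resulting limits by $\mathbb R^2\times Y'$, with probability measures $\nu'$ on $Y'$. At a point $q$ realizing the maximum, we get a limit $\mathbb R^2\times Y_*$, where $Y_*$ is not a point. Moreover, $K$ is generated by loops at $q$ of length at most $C_0\rho$. We normalize $\theta(q)=0$.

**Step 3: transport along $\Sigma$.** Let $\chi$ be a smooth cut-off function, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Work either in $N$ with $g=1$, or in $\tilde M$ with $g$ in the centre of $K$. For $\sigma$ a fixed multiple of $\rho$, set
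$$W_{g,\sigma}(y)=\int\chi\Big(\frac{d(y,y')}\sigma\Big)\chi\Big(\frac{d(gy,y')}\sigma\Big)dy',\qquad V_\sigma=W_{1,\sigma}.$$
These functions descend to $N$. They satisfy $W_{g,\sigma}\le V_\sigma$, and $V_\sigma(y)$ is comparable to $\mathrm{vol}\,B_\sigma(y)$.

To compute $\xi W_{g,\sigma}$, move both $y$ and $y'$ by the flow of $\xi$, which commutes with $g$. The derivative of a distance is bounded by the integral of $|\nabla\xi|$ along the corresponding minimal geodesic. The change of variables contributes a term $\mathrm{div}\,\xi$. Now integrate in $y$, substituting $gy$ for $y$ in the term involving $d(gy,y')$. The segment inequality on balls of radius comparable to $\sigma$, together with (1), gives
$$\int_{\{|t|\le\rho,\ |\theta|\le n+2\}}\frac{|\xi W_{g,\sigma}|}{V_\sigma}\le C\int_{\{|t|\le C\rho,\ |\theta|\le n+3\}}|\nabla\xi|=o(\rho v),$$
uniformly in $g$. Hence, by (2) and (3),
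$$\operatorname*{osc}_{|s|\le n+1}\frac{I_f(\rho,s)}{I_1(\rho,s)}\longrightarrow0.\tag{5}$$
This holds for $f=W_{g,\sigma}/V_\sigma$. It also holds for every Lipschitz function $f$ of $V_\sigma/V_\tau$, where $\sigma\le\tau$ are fixed multiples of $\rho$.

**Step 4: the case $\dim Y_*=2$.** Here $N$ is non-collapsed at scale $\rho$. By volume comparison, at most $n(A)$ elements of $K$ displace $\tilde q$ by at most $A\rho$, where $n(A)$ does not depend on $i$.

Let $e_0$ be a common exponent of the groups $[K_i,K_i]$. Let $h$ be one of the generators of $K$ from Step 2. Then $g=h^{e_0}$ is central in $K$, so its displacement function descends to $N$. On $\bar B_{2\rho}(q)$, this function is at most $\sigma/4$, where $\sigma=4(C_0e_0+4)\rho$. So $f=W_{g,\sigma}/V_\sigma\ge c>0$ on the support of $\psi_{\rho,0}$.

Take $n=n(2\sigma/\rho+4)$. By (5), $I_f(\rho,j)>0$ for $j=0,\dots,n$. Thus $g$ has displacement at most $2\sigma$ somewhere in $b^j\bar B_{2\rho}(q)$. The element $b^{-j}gb^j$ is also central in $K$, and it therefore displaces $\tilde q$ by at most $2\sigma+4\rho$.

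Two of these $n+1$ conjugates coincide, so $[b,h]^{e_0n!}=1$. The elements $[b,h]$, together with $[K,K]$, generate $[G,G]$. Hence $(G_i)$ is tame.

**Step 5: the case $\dim Y_*=1$.** Take $n=1$, and from now on measure lengths in units of $\rho$. Passing to the limit in (5), we see that each function $V_\sigma/V_\tau$ has the same distribution on every $(Y',\nu')$ as on $Y_*$. As $\sigma\to0$, the ratio $V_\sigma/V_{2\sigma}$ tends almost everywhere to $2^{-2-\dim Y'}$. So every $Y'$ is one-dimensional. The family of these limits is compact, hence their diameters are at least some $\ell>0$.

Choose points $x_1,\dots,x_m=q$ of $\Sigma\subset M$ with $\theta(x_j)=j/m$, where $m=\lceil1/\rho\rceil$. By (4), cyclically consecutive points are at distance at most $2$.

*Suppose that $Y_*$ is an interval.* Near each $x_j$, choose a point $y_j$ approximating the midpoint of the corresponding $Y'$, or any point if $Y'$ is a circle. The ball $B_{\ell/4}(y_j)$ is $o(1)$-close to a Euclidean 3-ball. In each limit $\mathbb R^2\times Y'$, the centres of Euclidean balls of radius $\ell/4$ form a connected set. By compactness, for a fixed $r>0$ and large $i$, consecutive points $y_j$ are joined by paths of $r$-regular points of bounded length.

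These paths form a loop winding once around the cylinder. By (T), its class $b'\in bK$ satisfies $b'zb'^{-1}=z^{\pm1}$, where $z=z(y_m)\in K$.

Now apply Lemma 9 to $\rho^{-1}N\to\mathbb R^2\times Y_*$. As $Y_*$ is an interval, we have $l=0$. So loops at $y_m$ of length $o(1)$ generate a subgroup of bounded index in $K$. This subgroup lies in $\langle z\rangle$ by Lemma 7. Thus $\langle b'^2,z\rangle$ is abelian of bounded index in $G$.

*Suppose that $Y_*$ is a circle.* Then $V_\sigma/V_\tau$ is constant on $Y_*$, and hence equals the same constant on each $Y'$. As $\tau\to\infty$, the function $V_\tau/\tau^2$ tends to a universal constant. So $V_\sigma$ is constant on $Y'$ and has the same value as on $Y_*$.

If $Y'$ were an interval, this would force a constant density. But then, for small $\sigma$, the value of $V_\sigma$ at an endpoint would be half its value at the midpoint. So $Y'$ is a circle, and it has the same length as $Y_*$.

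Fix $w=C_0L+4$, where $L$ is a Lipschitz constant for $u$. On balls of a large fixed radius about the $x_j$, choose continuous maps $\vartheta_j$ to $Y_*$ such that $(u/\rho,\vartheta_j)$ are $o(1)$-approximations to $\mathbb R^2\times Y_*$. Consecutive maps $\vartheta_j$ agree up to an isometry of $Y_*$ and an error $o(1)$. These isometries define a flat $Y_*$-bundle $S$ over the circle of length $1/\rho$.

Patching with a partition of unity in $\theta$, we obtain a map
$$F:\{|t/\rho|<w\}\to S\times(-w,w).$$
It satisfies the hypotheses of Lemma 8, because (4) prevents distant points from having nearby images. The loops considered in that lemma include the generators of $K$ and a loop in $bK$. Hence $G$ has an abelian subgroup of index at most $2$. $\square$

### Proof of Theorem 5

Say that $(M_i,p_i)$ has *type $k$* if it converges to $\mathbb R^k$ and $G_i$ is generated by loops of length $o(1)$. We show by descending induction that sequences of type $k\ge1$ are tame.

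For $k=4$, the groups $G_i$ are eventually trivial. Indeed, unit balls have almost Euclidean volume, and a non-trivial short loop would contradict Bishop–Gromov in $\tilde M_i$. For $k=3$, the groups are cyclic by Lemma 7.

Let $k\in\{1,2\}$. Rescale as in Lemma 6 and apply Lemma 9. Since $Y$ is not a point,
$$k':=k+l+\dim Y_0>k.$$
Blowing up slowly at a regular point of the limit turns $(N_i)$ into a sequence of type $k'$. Thus $(K_i)$ is tame, and we are done if $l=0$. For $l\ge1$, there are four cases.

- **$k'=4$.** Then $K_i$ is trivial, and $G_i$ is a quotient of the fixed virtually abelian group $\Lambda$.
- **$k'=3$ and $l=1$.** The limit of $N_i$ is $\mathbb R^3$, or the product of $\mathbb R^2$ with a circle or an interval. By Lemma 7 at an interior point $y$, we have $K_i=\langle z_i\rangle$. Take $\lambda\in\Lambda$ of infinite order and join $y$ to $\lambda y$ through interior points. By (T), some $b_i\in G_i$ lying over $\lambda$ satisfies $b_iz_ib_i^{-1}=z_i^{\pm1}$. Then $\langle b_i^2,z_i\rangle$ is abelian of bounded index.
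- **$k'=3$ and $l=2$.** The rescaled $M_i$ converge to $\mathbb R\times T^2$, with $T^2$ flat. Apply Lemma 8 to continuous approximations, with $w$ large compared to the lengths of the generators.
- **$k'=2$.** This is Proposition 10.

Finally, take any admissible sequence, scaled to have diameter $1$, and apply Lemma 9 with $k=0$. Approximating the map $Y\to T^l$ gives surjections $G_i\to\mathbb Z^l$. Since $G_i$ is finite, $l=0$. So $K_i$ has bounded index, and $Y_0$ is not a point. A slow blow-up of $N_i$ at a regular point has type at least $1$. Hence $(K_i)$ is tame, and so is $(G_i)$. $\square$

## Proof of the main result

**Dimensions $n\le4$.** Taking products with tori and passing to the orientation cover, we may assume that $M$ is an oriented 4-manifold. By [KW, Theorem 1], $\pi_1(M)$ has a subgroup $\mathcal N$ of universally bounded index which admits a central series with at most four factors, all cyclic. Every subgroup of $\mathcal N$ inherits such a series.

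We claim that there is a universal $e$ such that every subgroup of $\mathcal N$ of class at most $2$ has commutator subgroup of exponent dividing $e$. If $\mathcal N$ is finite, this is Theorem 5 applied to covers of $M$.

If $\mathcal N$ is infinite, we use the splitting theorem, as in [BNS2]. We have $\tilde M=\mathbb R^l\times Z$, where $Z$ is closed and simply connected, and $\dim Z\le3$. As in Lemma 9, $\mathcal N$ acts on $\mathbb R^l$ by translations. The group $\mathrm{Isom}(Z)$ embeds in $O(4)$, by uniformization or by the convergence of the Ricci flow to a round metric [Ha]. In an irreducible unitary representation of a group of class $2$, commutators are scalars of determinant $1$. The dimensions involved are at most $4$, so the exponent divides $12$. This proves the claim.

Suppose now that $\mathcal N$ has class $j\ge2$. The last non-trivial term $\gamma_j(\mathcal N)$ of its lower central series is generated by central commutators $[x,y]$. For these, $\langle x,y\rangle$ has class at most $2$. So $\gamma_j(\mathcal N)$ has exponent dividing $e$. By multilinearity of $j$-fold commutators, the subgroup generated by $e$-th powers has class at most $j-1$. Its index is at most $e^4$. After at most three such steps, we reach an abelian subgroup of index at most $e^{12}$ in $\mathcal N$.

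**Dimensions $n\ge5$.** Let $M=P/G$ be given by Theorem 1, so that $\pi_1(M)=G$. An abelian subgroup of $G$ projects to a subgroup of $(\mathbb Z/k)^2$ on which the determinant form vanishes. Such a subgroup has order at most $k$. Hence abelian subgroups have index at least $k$ in $G$, and also in any group surjecting onto $G$. This settles $n=5$. For $n\ge7$, take $M\times S^{n-5}$.

For $n=6$, note that $\Gamma$ has four orbits of poles, so $H^2(B;\mathbb R)^\Gamma$ has dimension $3$. The kernel of
$$H^2(B;\mathbb R)\to H^2(P^\circ;\mathbb R)=H^2(P;\mathbb R)$$
is spanned by the two Chern classes. Thus $H^2(M;\mathbb R)=H^2(P;\mathbb R)^G\ne0$. By Lemma 3, some circle bundle over $M$ has a metric with $\mathrm{Ric}>0$. Its fundamental group surjects onto $G$. $\square$
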